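# Systems of $r$ quadratic equations and inequalities in $4r$ variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the expected asymptotic formula for every nonsingular system of $r\ge2$ quadratic equations and inequalities in $n\ge 4r$ variables. For equations this passes the square-root barrier $n\ge 4r+1$, recently reached by Kim and Yeon. It covers, for example, every smooth intersection of two quadrics in $\mathbb P^7$. For inequalities it is a quantitative Oppenheim theorem for systems, with no Diophantine condition, where more than $8r$ variables were previously needed. The mixed case gives the distribution of the values of an irrational quadratic map at the integer points of an intersection of quadrics.

## 1. Introduction

### 1.1 Known results

Sargent [S1, Problem 1.1] asks how $P(X\cap\mathbb Z^n)$ is distributed when $X\subset\mathbb R^n$ is a variety defined over $\mathbb Q$ and $P$ is a real polynomial map. In [S1, S2] he treats a quadric $X$ and a linear map $P$. Like Margulis's proof of the Oppenheim conjecture, his method needs unipotent elements in the stabiliser of $(X,P)$. Once two quadratic forms are involved, this stabiliser is in general finite.

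We treat the case where $X$ and $P$ are given by $r$ quadratic polynomials in total. Its two extremes are classical problems.

**Equations.** For a smooth complete intersection of $r$ quadrics, the Hardy–Littlewood asymptotic formula was proved by Birch [Bi] for $n\ge 2r^2+3r$ and by Rydin Myerson [RM] for $n\ge 9r$. For $r=2$, Munshi [Mu] obtained $n\ge11$, and Li, Rydin Myerson and Vishe [LRV] obtained $n\ge10$. The best result is that of Kim and Yeon [KY], who obtain $n\ge4r+1$ with a power saving.

This is the square-root barrier. The exponential sums have typical size $T^{n/2}$, which is smaller than the main term $T^{n-2r}$ only if $n>4r$. For $r\ge2$ the barrier has been passed only for special families, as in [BM]. For singular systems, [RM] requires every nonzero form in the real pencil to have rank greater than $8r$.

**Inequalities.** For one irrational form in $n\ge5$ variables, the asymptotic formula is due to Eskin, Margulis and Mozes [EMM] and to Götze [Gö]; see also [BGHM]. For systems, the best general result I know is Müller's [Mü1, Mü2], which also requires rank greater than $8r$. Results in fewer variables concern special or generic systems, for example [Go, BGH].

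### 1.2 New results

Let $F=(F_1,\dots,F_r)$ be real quadratic polynomials in $n$ variables with $F(0)=0$, and let $Q=(Q_1,\dots,Q_r)$ be their homogeneous quadratic parts. For $\xi\in\mathbb R^r$ write $\xi\cdot Q(x)=\frac12x^{\mathsf T}A_\xi x$ with $A_\xi$ symmetric. Call $Q$ *nonsingular* if the gradients $\nabla Q_i$ are linearly independent at every nonzero complex zero of $Q$. We always assume one of the following.

* **(A)** $r\ge2$, $n\ge4r$, and $Q$ is nonsingular.
* **(B)** $\operatorname{rank}A_\xi>4r$ for every $\xi\in\mathbb R^r\setminus\{0\}$.

Write $F=(f,P)$, where $f=(F_1,\dots,F_k)$ has integer coefficients, $0\le k\le r$, and $P$ has $s=r-k$ components. The following condition is necessary for $P$ to have dense values on the integer points of a level set of $f$.

* **(I)** If $\theta\in\mathbb R^r$ and $\theta\cdot F$ has rational coefficients, then $\theta_{k+1}=\dots=\theta_r=0$.

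Put $e(y)=e^{2\pi iy}$, and let $c(\theta)$ be the mean value of $e(\theta\cdot F(x))$ on $\mathbb Z^n$. By Weyl's theorem, $c(\theta)=0$ unless $\theta\cdot F$ has rational coefficients. For $w\in C_c^\infty(\mathbb R^n)$ and $b'\in\mathbb Z^k$ put
$$I_w(\xi)=\int w(x)e(\xi\cdot Q(x))\,dx,\qquad \mathfrak J_w(y)=\int_{\mathbb R^r} I_w(\xi)e(-\xi\cdot y)\,d\xi,$$
$$\mathfrak S(b')=\sum_{\theta'\in\mathbb Q^k/\mathbb Z^k}c(\theta',0)\,e(-\theta'\cdot b').$$
Thus $\mathfrak J_w$ and $\mathfrak S$ are the usual singular integral and series. We shall see that both converge absolutely.

**Theorem 1.** *Assume (A) or (B), and assume (I). Let $w\in C_c^\infty(\mathbb R^n)$ and let $U\subset\mathbb R^s$ be a bounded box. As $T\to\infty$, uniformly in $b=(b',b'')\in\mathbb Z^k\times\mathbb R^s$,*
$$\sum_{\substack{x\in\mathbb Z^n\\ f(x)=b',\ P(x)\in b''+U}}w(x/T)=\mathfrak S(b')\,\mathfrak J_w(b/T^2)\operatorname{vol}(U)\,T^{n-2r}+o(T^{n-2r}).$$

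Here $\mathfrak S=1$ if $k=0$, and $\operatorname{vol}(U)=1$ if $s=0$.

**Corollary 2.**

1. *Let $X\subset\mathbb P^{n-1}_{\mathbb Q}$ be a smooth complete intersection of $r\ge2$ quadrics, with $n\ge4r$. The number of $x\in\mathbb Z^n\cap[-T,T]^n$ on the cone over $X$ is $(C+o(1))T^{n-2r}$, where $C$ is the product of the local densities. Moreover $X$ satisfies the Hasse principle and weak approximation.*
2. *Let $Q$ satisfy (A) or (B) and have a nonsingular real zero. Suppose that no nontrivial real combination of the $Q_i$ is a rational form. Then there is $C>0$ such that, for every bounded open box $U\subset\mathbb R^r$,*
$$\#\{x\in\mathbb Z^n\cap[-T,T]^n:Q(x)\in U\}\sim C\operatorname{vol}(U)\,T^{n-2r}.$$
3. *In Theorem 1, suppose that $Q$ has a nonsingular real zero and that $X=\{f=b'\}$ has a nonsingular $\mathbb Z_p$-point for every $p$. Then $P(X\cap\mathbb Z^n)$ is dense in $\mathbb R^s$.*

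For $r=2$, the Hasse principle in part 1 is due to Heath-Brown [HB]; the asymptotic formula in eight variables is new.

The condition $r\ge2$ in (A) cannot be dropped. The equation $x_1x_2=x_3x_4$ has $\asymp T^2\log T$ solutions, and the formula also fails for some irrational quaternary forms [EMM]. Unlike [KY], we obtain no power saving in the error term.

### 1.3 Method

As in [Gö, BGHM, KY], we bound the exponential sum by $T^{n/2}\alpha^{1/2}$, where $\alpha$ is the height of a lattice in $\mathbb R^{2n}$, and we study $\alpha$ by the method of [EMM]. Kim and Yeon control the moments of $\alpha$ of order less than $2r/n$, up to a factor $T^\varepsilon$. For $n=4r$ two further things are needed.

The first is a tail bound *beyond* the exponent $2r/n=1/2$, with no factor $T^\varepsilon$ (Theorem 9). We show that only one kind of cusp excursion can attain the critical exponent, and that such excursions are rare when $r\ge2$. Combining a Margulis inequality with an avoidance estimate is in the spirit of Kim [K]. Our use of quantitative nondivergence resembles that of Beresnevich and Yang [BY].

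The second is cancellation in the minor arc integral (Proposition 10). Following Marklof [Ma], we apply the theorems of Ratner and Shah to theta functions. Every limit of the normalised minor arc integral is a tempered distribution in $w$, and its invariance properties force it to vanish.

**Notation.** We write $|\cdot|$ for the sup norm on $\mathbb R^r$ and $\|\cdot\|$ for Euclidean norms. Implied constants may depend on $F$ and on other fixed data, such as $w$ or a bounded set containing $\theta$.

## 2. The pencil

Under either hypothesis the map $\xi\mapsto A_\xi$ is injective. Let $\sigma_1(\xi)\le\dots\le\sigma_n(\xi)$ be the absolute values of the eigenvalues of $A_\xi$, and put
$$D(\xi)=\prod_{j=1}^n(1+\sigma_j(\xi)).$$

**Lemma 3.** *Assume (A). For $0<\gamma<1$, the function $|\det A_\xi|^{-\gamma}$ is integrable on $\Omega=\{1\le|\xi|\le2\}$. Hence, for $r/n<\gamma<1$ and $R\ge1$,*
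$$\int_{|\xi|\ge R}D(\xi)^{-\gamma}\,d\xi\ll_\gamma R^{r-n\gamma}.\tag{1}$$

*Proof.* By nonsingularity and compactness, there is $c_0>0$ with $\|Q(z)\|+\|A_\xi z\|\ge2c_0$ for all $\xi\in\Omega$ and all unit vectors $z\in\mathbb C^n$. Let $\Omega_l\subset\Omega$ be the set where exactly $l$ of the $\sigma_j$ are at most $c_0$. We need only consider $l\ge1$.

We claim that for $\xi\in\Omega_l$ there are real unit vectors $x_1,\dots,x_l$ with
$$\|A_\xi x_j\|\le\sigma_j(\xi),\qquad\|Q(x_1)\wedge\dots\wedge Q(x_l)\|\ge(c_0/16)^l.\tag{2}$$
Suppose $x_1,\dots,x_{j-1}$ have been chosen, and let $\Pi\subset\mathbb R^r$ be the span of their images under $Q$. Let $E$ be a $j$-dimensional space spanned by eigenvectors belonging to $\sigma_1,\dots,\sigma_j$. Any $j-1$ quadratic forms have a common nonzero zero in $E\otimes\mathbb C$. So there is a unit vector $z=x+iy\in E\otimes\mathbb C$ with $Q(z)\perp\Pi$. Since $\|A_\xi z\|\le c_0$, we have $\|Q(z)\|\ge c_0$. Now
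$$Q(z)=(1-i)Q(x)-(1+i)Q(y)+iQ(x+y).$$
Thus one of $x,y,x+y$ has image at distance at least $c_0/4$ from $\Pi$. Normalising it gives $x_j$, and the claim follows.

The conditions (2) are semialgebraic. We may therefore choose the $x_j$ as semialgebraic functions of $\xi$, and these are $C^1$ on an open subset of full measure in $\Omega_l$ (see [vdD]). Put $\phi_j(\xi)=\xi\cdot Q(x_j(\xi))$. Then $|\phi_j|\le\sigma_j$, and
$$\omega_j:=Q(x_j)\cdot d\xi=d\phi_j-(A_\xi x_j)\cdot dx_j .$$
Let $S=\{\xi\in\Omega_l:\sigma_j(\xi)\le\varepsilon_j\text{ for }j\le l\}$. By (2),
$$\operatorname{meas}S\ll\sum_{\#I=r-l}\int_S|\omega_1\wedge\dots\wedge\omega_l\wedge d\xi_I|.$$

Expand the wedge product. Each term is at most $\prod_{j\notin J}\varepsilon_j\int_S|\det d\Phi|$ for some $J\subset\{1,\dots,l\}$. Here the components of $\Phi$ are the $\phi_j$ for $j\in J$, one coordinate of $x_j$ for each $j\notin J$, and the $\xi_i$ for $i\in I$. There are finitely many such maps $\Phi$. They are semialgebraic, so their fibres have boundedly many isolated points. The area formula gives
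$$\int_S|\det d\Phi|\ll\operatorname{meas}\Phi(S)\ll\prod_{j\in J}\varepsilon_j .$$

Hence $\operatorname{meas}S\ll\varepsilon_1\cdots\varepsilon_l$. In particular $\det A_\xi\ne0$ almost everywhere, and summing over dyadic $\varepsilon_j$ proves integrability. Homogeneity gives (1). ∎

We call (A) with $n=4r$ the *critical case*, and all other cases *subcritical*. In the subcritical cases $n>4r$, and
$$\int_{\mathbb R^r}D(\xi)^{-\gamma}\,d\xi<\infty\quad\text{for some }\gamma<\tfrac14.\tag{3}$$
This follows from (1) under (A), and from $D(\xi)\gg(1+|\xi|)^{4r+1}$ under (B).

In all cases $D^{-1/2}$ is integrable. Squaring and integrating by parts gives
$$|I_w(\xi)|^2\ll\int_{\|y\|\ll1}(1+\|A_\xi y\|)^{-2n}\,dy\ll D(\xi)^{-1}.$$
So $I_w$ is integrable, and $\mathfrak J_w$ is the bounded continuous density of the push-forward of $w\,dx$ under $Q$.

### The symplectic setting

Give $\mathbb R^{2n}=\mathbb R^n\oplus\mathbb R^n$ its standard symplectic form. A subspace is *degenerate* if the restriction of this form to it has nonzero radical. For symmetric $A$ put $X(A)(x,y)=(0,Ax)$ and $Y(A)(x,y)=(Ay,0)$. Define
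$$u_\theta=\exp X(A_\theta),\qquad a_t(x,y)=(x/t,\,ty),\qquad\text{so that}\quad a_tu_\theta=u_{t^2\theta}a_t .$$

The exterior algebra $V=\bigwedge\mathbb R^{2n}$ is an orthogonal sum of weight spaces, on which $a_t$ acts by $t^j$ with $-n\le j\le n$. The space of weight $-n$ is spanned by $v_0=e_1\wedge\dots\wedge e_n$. Thus $t^n\|a_tv\|$ is nondecreasing in $t$, and for $t\ge1$,
$$\|v\|\le t^n\|a_tv\|,\qquad \operatorname{dist}(v,\mathbb Rv_0)\le t^{n-1}\|a_tv\|.\tag{4}$$

Assume (A) for the rest of this section. If $\det A_\xi\neq0$, then $X(A_\xi)$ and $Y(A_\xi^{-1})$ generate a copy $\mathfrak s_\xi$ of $\mathfrak{sl}_2(\mathbb R)$, which contains the generator of $\{a_t\}$. Let $\mathfrak g$ be the Lie algebra generated by all the $\mathfrak s_\xi$. It contains $X(A_\theta)$ for every $\theta$. Put
$$Z=\operatorname{span}\{u_\theta v_0:\theta\in\mathbb R^r\}\subset V .$$
This subspace is invariant under $a_t$.

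**Lemma 4.**

1. *The space $\mathcal A=\{A:X(A)\in\mathfrak g\}$ has dimension at least $n$, and the forms $x^{\mathsf T}Ax$, $A\in\mathcal A$, have no common nonzero zero.*
2. *No $\mathfrak g$-invariant subspace of $\mathbb R^{2n}$ is degenerate.*
3. *$Z$ contains no nonzero $\mathfrak g$-invariant subspace.*

*Proof.* Since $r\ge2$, there are two members $A,A'$ of the pencil that form a nonsingular pair, with $A$ invertible. Indeed, a generic pair is nonsingular away from $\{Q=0\}$ by Bertini's theorem, and along $\{Q=0\}$ by hypothesis.

The matrix $B=A^{-1}A'$ has $n$ distinct complex eigenvalues. Otherwise it has an eigenvector $z$ with $z^{\mathsf T}Az=0$, found either in an eigenspace of dimension at least two or at the start of a Jordan chain. Such a $z$ is a singular zero of the pair.

The element $[Y(A^{-1}),X(A')]\in\mathfrak g$ is the map $(x,y)\mapsto(Bx,-B^{\mathsf T}y)$. Repeated brackets with it show that $X(AB^j)$ and $Y(B^jA^{-1})$ lie in $\mathfrak g$ for all $j\ge0$. Choose complex coordinates in which $A$ is the identity and $B$ is diagonal. Then $\mathfrak g\otimes\mathbb C$ contains $X(C)$ and $Y(C)$ for every diagonal $C$. This proves 1.

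It also shows that $\mathfrak g\otimes\mathbb C$ contains $\mathfrak{sl}_2(\mathbb C)^n$, acting on a sum of $n$ mutually orthogonal symplectic planes. An invariant subspace is a sum of some of these planes. This proves 2.

By 2, $\mathfrak g$ acts completely reducibly on $\mathbb R^{2n}$, so it is reductive. It is generated by copies of $\mathfrak{sl}_2$, so it is semisimple. Suppose $0\ne W\subset Z$ is invariant. The module generated by $v_0$ contains $Z$, and splits as $W\oplus W'$. The lowest weight space is a line, so $v_0$ lies in $W$ or in $W'$. As $v_0$ generates the module, it lies in $W$.

Hence $X(C)v_0\in Z$ for all $C\in\mathcal A$. These vectors have weight $2-n$ and span a space of dimension at least $n$. But the part of $Z$ of weight $2-n$ is $\{X(A_\theta)v_0:\theta\in\mathbb R^r\}$, of dimension $r<n$. This proves 3. ∎

**Lemma 5.** *Let $E$ be a finite-dimensional representation of $\mathrm{Sp}(2n,\mathbb R)$, and let $E^{\mathfrak g}$ be the subspace killed by $\mathfrak g$. For $p\in E$ and $t\ge1$,*
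$$\sup_{|\theta|\le1}\|a_tu_\theta p\|\gg_E t\operatorname{dist}(p,E^{\mathfrak g}).$$

*Proof.* Let $\pi_+$ be the projection onto the positive weights. The weights are integers, so it suffices to show that the seminorm $\sup_{|\theta|\le1}\|\pi_+u_\theta p\|$ vanishes only on $E^{\mathfrak g}$.

If it vanishes at $p$, then $\pi_+X(A_\xi)^jp=0$ for all $\xi$ and all $j\ge0$. Suppose $p$ has a component $p'\neq0$ in the sum of the nontrivial irreducible $\mathfrak s_\xi$-submodules. The last nonzero vector $X(A_\xi)^jp'$ is then a sum of highest weight vectors of positive weight, a contradiction. So every $\mathfrak s_\xi$ kills $p$. ∎

## 3. Estimates for a single vector

For $v\in V$ and $t\ge1$, put $\ell(\theta)=t^n\|a_tu_\theta v\|$. The next lemma is an analogue for vectors of the repulsion inequalities of [BG, Mü2, RM].

**Lemma 6.** *For $\theta,\theta'$ in a bounded set, $\ \ell(\theta)\ell(\theta')\gg D(t^2(\theta-\theta'))\,\|v\|^2$.*

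*Proof.* Replacing $v$ by $u_{(\theta+\theta')/2}v$, we may assume $\theta'=-\theta$. After an orthogonal change of variables, $A_\theta=\operatorname{diag}(\lambda_i)$. Then $g_\pm=a_tu_{\pm\theta}$ is a direct sum of $2\times2$ blocks. Put
$$\mu_i=(t^{-4}+\lambda_i^2)^{1/4},\qquad C=\bigoplus_i\begin{pmatrix}\mu_i&0\\0&\mu_i^{-1}\end{pmatrix},\qquad G=\bigoplus_it^2\begin{pmatrix}\mu_i^2&\lambda_i\\ \lambda_i&\mu_i^2\end{pmatrix}.$$
The blocks of $G$ are positive definite of determinant one, and direct computation gives $g_\pm^{\mathsf T}g_\pm=CG^{\pm1}C$. By Cauchy–Schwarz in $V$,
$$\|g_+v\|\,\|g_-v\|=\|G^{1/2}Cv\|\,\|G^{-1/2}Cv\|\ge\|Cv\|^2\ge\|v\|^2\prod_i\min(\mu_i,\mu_i^{-1})^2 .$$
Finally, $\mu_i\ll1$ and $\mu_i^2\asymp t^{-2}(1+t^2|\lambda_i|)$. ∎

Call $v\in V$ *degenerate* if it is the wedge of a basis of a degenerate subspace.

**Lemma 7.** *There is $\delta_0>0$ such that, for all degenerate $v$, all $t\ge1$ and all $L>0$,*
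$$\operatorname{meas}\{|\theta|\le1:\ell(\theta)\le L\|v\|\}\ll t^{-2r}L^{1/2-\delta_0}.$$

*Proof.* Let $\|v\|=1$ and call the set $S$. By (4), $\ell\gg1$, so we may assume $L\ge1$. Fix $\theta_0\in S$. By Lemma 6,
$$S\subset\theta_0+t^{-2}\{\xi:D(\xi)\ll L^2\}.$$
In the subcritical cases, (3) gives $\operatorname{meas}S\ll t^{-2r}L^{2\gamma}$, as required.

In the critical case, define $R$ by $R^r=L^{1/2+1/(2n^2)}$. By (1) with $\gamma=1/2$, the part of $S$ with $|\theta-\theta_0|\ge R/t^2$ has measure
$$\ll t^{-2r}LR^{-r}=t^{-2r}L^{1/2-1/(2n^2)}.$$
The rest of $S$ lies in the cube $\mathcal C=\{|\theta-\theta_0|\le2\rho/t^2\}$, where $\rho=\min(R,t^2)$.

Put $t'=t/\sqrt\rho\ge1$ and $v'=a_{t'}u_{\theta_0}v$. Then $v'$ is degenerate, $\|v'\|\gg (t')^{-n}$, and
$$a_tu_{\theta_0+\rho\eta/t^2}\,v=a_{\sqrt\rho}\,u_\eta v'.$$
The degenerate unit vectors form a compact set, which misses $V^{\mathfrak g}$ by Lemma 4(2). So $\operatorname{dist}(v',V^{\mathfrak g})\gg\|v'\|$, and Lemma 5 gives
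$$\sup_{\mathcal C}\ell\gg t^n\sqrt\rho\,(t')^{-n}=\rho^{(n+1)/2}.$$

We use the Remez inequality [BrG]: a polynomial $p\neq0$ of degree at most $d$ satisfies $|p|\le\varepsilon\sup_{\mathcal C}|p|$ on a proportion $O_{d,r}(\varepsilon^{1/d})$ of $\mathcal C$. The polynomial $\ell^2$ has degree at most $2n$, so
$$\operatorname{meas}(S\cap\mathcal C)\ll t^{-2r}\rho^r\,(L^2/\rho^{n+1})^{1/(2n)}.$$
The right side increases with $\rho$, so we may replace $\rho$ by $R$. Since $R\ge L^{2/n}$, the result is at most $t^{-2r}R^rL^{-1/n^2}=t^{-2r}L^{1/2-1/(2n^2)}$. ∎

Put $\beta=\frac12-\frac{\delta_0}2$. We take $\delta_0<1/2$, and in the subcritical cases so small that $\beta n>2r$. Dyadic summation gives
$$\int_{|\theta|\le1}\|a_tu_\theta v\|^{-\beta}\,d\theta\ll t^{\beta n-2r}\|v\|^{-\beta}\qquad(v\text{ degenerate},\ t\ge1).\tag{5}$$

## 4. Large values of the height

All lattices $\Lambda$ in this section have the form $g\mathbb Z^{2n}$ with $g\in\mathrm{Sp}(2n,\mathbb R)$. For a subgroup $\Delta\subset\Lambda$, let $\|\Delta\|$ be the norm of the wedge of a basis, with $\|\{0\}\|=1$. Put
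$$\alpha(\Lambda)=\max_{\Delta\subset\Lambda}\|\Delta\|^{-1},\qquad\Lambda_{T,\theta}=a_Tu_\theta\mathbb Z^{2n}.$$
We use the standard inequality (see [EMM, Lemma 5.6])
$$\|\Delta\cap\Delta'\|\,\|\Delta+\Delta'\|\le\|\Delta\|\,\|\Delta'\|.\tag{6}$$
Also, *if $\|\Delta\|<1$, then $\Delta$ spans a degenerate subspace*. Indeed, the determinant of the symplectic form on a basis of $\Delta$ is an integer of absolute value at most $\|\Delta\|^2$.

### Fast ascents are rare

Let $\mathcal E(\tau,L)$ be the set of lattices $\Lambda$ such that $\alpha(a_\tau u_\eta\Lambda)\ge\tau^n/L$ for some $|\eta|\le2$.

**Lemma 8.** *Assume (A). There are $c_1,c_2\in(0,1]$ such that, for all $\sigma,\tau\ge1$ and $L>0$,*
$$\operatorname{meas}\{|\theta|\le2:\Lambda_{\sigma,\theta}\in\mathcal E(\tau,L)\}\ll\big(L\min(\sigma,\tau)^{-c_1}\big)^{c_2}.$$

*Proof.* We use the following case of the Kleinbock–Margulis theorem [KM, Theorem 5.2].

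> Let $g:\mathbb R^r\to\mathrm{GL}_d(\mathbb R)$ be a polynomial map of degree at most $n$, let $\mathcal C$ be a ball, and let $0<\rho\le1/d$. Suppose that $\sup_{\mathcal C}\|g(\theta)\Delta\|\ge\rho$ for every nonzero subgroup $\Delta\subset\mathbb Z^d$. Then $g(\theta)\mathbb Z^d$ has a nonzero vector shorter than $\varepsilon$ only on a proportion $O((\varepsilon/\rho)^{c_2})$ of $\mathcal C$. Here $c_2>0$ and the implied constant depend only on $r,d,n$.

Let $V_{\mathbb Z}=\bigwedge\mathbb Z^{2n}$, $d=\dim V$ and $\lambda=\min(\sigma,\tau)^{1/(d+1)}$. Let $\Psi\in\mathrm{GL}(V)$ act by $\lambda^{-1}$ on $Z$ and by $\lambda^d$ on $Z^\perp$.

If $\Lambda_{\sigma,\theta}\in\mathcal E(\tau,L)$, then some nonzero $v\in a_\sigma u_\theta V_{\mathbb Z}$ satisfies $\|a_\tau u_\eta v\|\le L\tau^{-n}$ with $|\eta|\le2$. Applying (4) to $u_\eta v$ gives $\|v\|\ll L$ and $\operatorname{dist}(v,Z)\ll L/\tau$. Hence $\|\Psi v\|\ll L/\lambda$.

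The lemma therefore follows from the quoted theorem with $g(\theta)=\Psi a_\sigma u_\theta$, once we show that
$$\varepsilon_0:=\sup_{|\theta|\le1}\|\Psi a_\sigma u_\theta\, p\|\gg1$$
for every decomposable unit vector $p\in E=\bigwedge^jV$, $1\le j\le d$.

On $E$, the map $\Psi$ is self-adjoint with eigenvalues at least $\lambda^{-d}\ge\sigma^{-1}$. So Lemma 5 gives $\operatorname{dist}(p,E^{\mathfrak g})\ll\varepsilon_0$. In particular $\|p-\pi_0p\|\ll\varepsilon_0$, where $\pi_0$ is the orthogonal projection onto weight zero.

The map $\Psi$ preserves $\bigwedge^jZ$, and its eigenvalues on the orthogonal complement are at least $1$. Taking $\theta=0$ gives $\operatorname{dist}(a_\sigma p,\bigwedge^jZ)\le\varepsilon_0$. Now $\pi_0$ preserves $\bigwedge^jZ$, and $\pi_0a_\sigma p=\pi_0p$. Therefore
$$\operatorname{dist}(p,E^{\mathfrak g})+\operatorname{dist}\big(p,\textstyle\bigwedge^jZ\big)\ll\varepsilon_0 .$$
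By Lemma 4(3), the left side does not vanish on the compact set of decomposable unit vectors. So $\varepsilon_0\gg1$. ∎

**Theorem 9.** *Assume (A) or (B), and let $\mathcal B\subset\mathbb R^r$ be a cube. There is $\delta>0$ such that, whenever $M,K\ge1$ and $MK=T^n$,*
$$\operatorname{meas}\{\theta\in\mathcal B:\alpha(\Lambda_{T,\theta})\ge M\}\ll T^{-2r}K^{1/2}\min(M,K)^{-\delta}.$$

In the critical case the right side is $M^{-1/2}\min(M,K)^{-\delta}$.

*Proof.* Rescaling $Q$, we may assume $\mathcal B=[-\frac12,\frac12]^r$. Call the set $S$, and put $m=\min(M,K)$. We first prove that there is $\delta_1>0$ such that, for all $0<\varepsilon<\delta_0/8$,
$$\operatorname{meas}S\ll_\varepsilon M^\varepsilon\,T^{-2r}K^{1/2}m^{-\delta_1}.\tag{7}$$

**Step 1: a Margulis inequality.** Let $t\ge2$. Choose $R_0\ge1$ such that the maps $a_tu_\theta$ with $|\theta|\le1$, and their inverses, have norm at most $R_0$ on $V$. Put
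$$\kappa_j=(2R_0^2)^{-j(2n-j)},\qquad h(\Lambda)=\max_{\Delta\subset\Lambda}\frac{\kappa_{\operatorname{rank}\Delta}}{\|\Delta\|}.$$
Then $1\le h\le\alpha\ll_th$ and $h(\mathbb Z^{2n})=1$.

Suppose that $|\theta|\le 1$ and $h(a_tu_\theta\Lambda)>1$, with the maximum attained at $a_tu_\theta\Delta$, of rank $j$. Then $\Delta$ is primitive and degenerate, and $\kappa_j/\|\Delta\|\ge R_0^{-2}h(\Lambda)$.

At most one primitive subgroup of each rank satisfies this last inequality. Indeed, given two, (6) would yield for some $i\ge1$
$$h(\Lambda)^2\ge\frac{\kappa_{j-i}\kappa_{j+i}}{\kappa_j^2}\,R_0^{-4}h(\Lambda)^2\ge4h(\Lambda)^2.$$
Applying (5) to these at most $2n$ subgroups gives
$$2^{-r}\int_{|\theta|\le1}\big(h^\beta1_{h>1}\big)(a_tu_\theta\Lambda)\,d\theta\le C_0\,t^{\beta n-2r}h(\Lambda)^\beta,\tag{8}$$
with $C_0$ independent of $t$ and $\Lambda$. Fix $t=t(\varepsilon)$ so large that $C_0\le t^{n\varepsilon}$.

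**Step 2: the last visit to $\{h=1\}$.** Let $\theta_1,\theta_2,\dots$ be independent and uniform in $[-1,1]^r$. Put $\Lambda_0=\mathbb Z^{2n}$ and $\Lambda_i=a_tu_{\theta_i}\Lambda_{i-1}$. Then
$$\Lambda_i=\Lambda_{t^i,\vartheta_i},\qquad\vartheta_i=\sum_{l=1}^it^{-2(l-1)}\theta_l .$$
For $i\ge1$, the density of $\vartheta_i$ is supported in $[-2,2]^r$, is at most $2^{-r}$, and equals $2^{-r}$ on $\mathcal B$.

Changing $T$ and $M$ by factors $O_\varepsilon(1)$ does not affect (7), and (7) is trivial for bounded $M$. So it suffices to bound $\mathbb P(h(\Lambda_N)\ge M)$ for $T=t^N$ and $M>1$.

Split this event according to the last time $N-j$ at which $h=1$, where $1\le j\le N$. Put
$$\tau=t^j,\qquad\sigma=T/\tau,\qquad L=\tau^n/M .$$
On the $j$-th part, $h(\Lambda_{N-j})=1$ and $\Lambda_{N-j}\in\mathcal E(\tau,L)$. Let $p_j$ be the probability that both of these conditions hold. Condition on $\Lambda_{N-j}$, apply (8) $j$ times, and use Markov's inequality. This gives
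$$\mathbb P(h(\Lambda_N)\ge M)\le\sum_{j=1}^Np_j\,M^{-\beta}\tau^{\beta n-2r+n\varepsilon}.\tag{9}$$

In the subcritical cases we use $p_j\le1$ and $\beta n>2r$. The sum is $\ll T^{-2r}K^\beta(MK)^\varepsilon$, which proves (7).

In the critical case, the $j$-th term of (9) equals $p_jM^{-1/2+\varepsilon}L^{-\delta_0/2+\varepsilon}$. Since $\alpha\ll_\varepsilon1$ on $\{h=1\}$, (4) shows that $p_j=0$ unless $L\gg_\varepsilon1$. For such $L$,
$$\min(\sigma,\tau)^n=\min(K/L,\,ML)\gg_\varepsilon m/L .$$
Lemma 8, or the trivial bound when $j=N$, now gives
$$p_j\ll_\varepsilon\min\big\{1,(L^2m^{-c_1/n})^{c_2}\big\}\ll_\varepsilon L^{\delta_0/4}m^{-\delta_1}.$$
For the second inequality we lowered the exponent $c_2$ to $\min(c_2,\delta_0/8)$, so $\delta_1>0$ is independent of $\varepsilon$. The values of $L$ form a geometric progression. Hence (9) is $\ll_\varepsilon M^{-1/2+\varepsilon}m^{-\delta_1}$, which is (7).

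**Step 3: removing $M^\varepsilon$.** Let $C_1$ be a large constant and put $T_1=C_1K$. If $T\le T_1$, then $M\ll m^n$, and the theorem follows from (7) with $\varepsilon$ small. So assume $T>T_1$, in which case $m=K$.

Partition $\mathcal B$ into equal cubes $I$ of side $\asymp T_1^{-2}$, with centres $\theta_I$. For $\theta\in S\cap I$, choose a primitive $\Delta\subset\mathbb Z^{2n}$ with $\|a_Tu_\theta\Delta\|\le KT^{-n}$. By (4) and the monotonicity of $t^n\|a_tv\|$,
$$1\ll K_I:=T_1^n\|a_{T_1}u_{\theta_I}\Delta\|\ll K .$$
For a subgroup of rank other than $n$, the same quantity is $\gg T_1$ by (4). These implied constants do not depend on $C_1$. So for large $C_1$, the subgroup $\Delta$ has rank $n$, and by (6) it is the same for all $\theta\in S\cap I$. It is degenerate, because $K_IT_1^{-n}<1$.

Write $\theta=\theta_I+\eta/T_1^2$, and apply Lemma 7 to $a_{T_1}u_{\theta_I}\Delta$ with expansion parameter $T/T_1$. This gives
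$$\operatorname{meas}(S\cap I)\ll T^{-2r}(K/K_I)^{1/2-\delta_0}.$$
If $K_I\asymp Y$, then $\alpha(\Lambda_{T_1,\theta})\gg T_1^n/Y$ throughout $I$. By (7) at scale $T_1$, the number of such cubes is $\ll_\varepsilon K^{n\varepsilon}Y^{1/2-\delta_1}$. Summing over dyadic $Y$ with $1\ll Y\ll K$ gives
$$\operatorname{meas}S\ll_\varepsilon T^{-2r}K^{1/2-\min(\delta_0,\delta_1)+n\varepsilon}\log 2K .$$
Taking $\varepsilon$ small completes the proof. ∎

## 5. Theta functions and cancellation

We recall some standard facts from [LV] and [MW, §§2–4]. For $z=(x,y)\in\mathbb R^{2n}$, let $\pi(z)\varphi(q)=e(y\cdot q)\varphi(q-x)$. Let $\mathcal J$ be the group of unitary operators on $L^2(\mathbb R^n)$ generated by the unit scalars, the $\pi(z)$, and the metaplectic group in the Weil representation.

This is a connected Lie group with $\mathcal J/U(1)=\mathrm{Sp}(2n,\mathbb R)\ltimes\mathbb R^{2n}$. It acts on Schwartz functions and on tempered distributions. If $\bar g$ is the image of $g$ in $\mathrm{Sp}(2n,\mathbb R)$, then $g\pi(z)g^{-1}\in U(1)\pi(\bar gz)$.

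The group $\mathcal J$ contains the dilation $\mathsf a_T\varphi(q)=T^{n/2}\varphi(Tq)$. It also contains the operator $\mathsf e[p]$ of multiplication by $e(p)$, for each real polynomial $p$ of degree at most two. The images of $\mathsf a_T$ and $\mathsf e[\theta\cdot F]$ are $a_T$ and $u_\theta$.

By the theta transformation formula, the distribution $\delta_{\mathbb Z^n}=\sum_{q\in\mathbb Z^n}\delta_q$ is fixed by a lattice $\Gamma\subset\mathcal J$ with image $\mathrm{Sp}(2n,\mathbb Z)$. On $\mathcal X=\mathcal J/\Gamma$ define
$$\Theta_w(g\Gamma)=(g\,\delta_{\mathbb Z^n})(w),\qquad\alpha(g\Gamma)=\alpha(\bar g\mathbb Z^{2n}),\qquad x_T(\theta)=\mathsf a_T\,\mathsf e[\theta\cdot F]\,\Gamma .$$
The function $\alpha$ is continuous, and it is proper by Mahler's criterion. We have $\alpha(x_T(\theta))=\alpha(\Lambda_{T,\theta})$ and
$$S_T(\theta):=\sum_{x\in\mathbb Z^n}w(x/T)\,e(\theta\cdot F(x))=T^{n/2}\,\Theta_w(x_T(\theta)).\tag{10}$$
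Moreover, for some Schwartz seminorm $\|\cdot\|_*$,
$$|\Theta_w|\le\|w\|_*\,\alpha^{1/2}.\tag{11}$$
To see this, put $\varphi=g^{-1}\bar w$. Poisson summation gives
$$|\Theta_w(g\Gamma)|^2=\Big|\sum_{q\in\mathbb Z^n}\varphi(q)\Big|^2\le\sum_{z\in\mathbb Z^{2n}}|\langle\pi(z)\varphi,\varphi\rangle|=\sum_{z\in\bar g\mathbb Z^{2n}}|\langle\pi(z)\bar w,\bar w\rangle| .$$
The last summand decays rapidly in $z$, and a lattice $\Lambda$ has $O(R^{2n}\alpha(\Lambda))$ points in a ball of radius $R\ge1$.

We need one consequence of Ratner's orbit closure theorem [Ra] and Shah's theorem [Sh, Theorem 1.4].

> **(RS)** Let $H\subset\mathcal J$ be a connected Lie subgroup with finite centre, locally isomorphic to $\mathrm{SL}_2(\mathbb R)$. Let $\{a(T)\}$ be a split one-parameter subgroup of $H$ that expands the unipotent subgroup $\{u(y)\}$ as $T\to\infty$. For each $x\in\mathcal X$ there is an $H$-invariant probability measure $\mu_x$ such that $\int_J\phi(a(T)u(y)x)\,dy\to\operatorname{meas}(J)\int\phi\,d\mu_x$ for all bounded intervals $J$ and all $\phi\in C_c(\mathcal X)$.

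Let $\psi\in C_c(\mathbb R^r)$ be supported in a cube $\mathcal B$. Let $\mu_T$ and $\nu_{T,b}$ be the images under $\theta\mapsto x_T(\theta)$ of the measures $1_{\mathcal B}\,d\theta$ and $\psi(\theta)e(-\theta\cdot b)\,d\theta$.

**Proposition 10.** *Consider the critical case. Suppose that along a sequence of pairs $(T,b)$ with $T\to\infty$ we have $b/T^2\to b_\infty$, and that $\mu_T\to\mu$ and $\nu_{T,b}\to\nu$ vaguely. Then*
$$\int_{\alpha\ge K}\alpha^{1/2}\,d|\nu|\ll K^{-\delta}\quad(K\ge1),\qquad\text{and}\qquad\int\Theta_w\,d\nu=0$$
*for every Schwartz function $w$.*

*Proof.* The set $\{\alpha>M\}$ is open, so Theorem 9 gives $\mu\{\alpha>M\}\ll M^{-1/2-\delta}$. Also $\nu=\varrho\mu$ with $|\varrho|\le\sup|\psi|$. This proves the first assertion. By (11), $\Xi(w)=\int\Theta_w\,d\nu$ is therefore a tempered distribution.

Fix $\xi$ with $\det A_\xi\ne0$. Let $H_\xi$ be the connected subgroup of the metaplectic group with Lie algebra $\mathfrak s_\xi$. It contains $\mathsf a_T$ and $u(y)=\mathsf e[y\,\xi\cdot Q]$.

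*The measure $\mu$ is $H_\xi$-invariant.* Complete the square: $\xi\cdot F(x)=\xi\cdot Q(x-x_0)+c_0$. For $\theta=y\xi+\theta^\perp$ with $\theta^\perp\perp\xi$, we have
$$x_T(\theta)=e(c_0y)\,\pi(x_0/T,0)\,\mathsf a_T\,u(y)\,x^\perp,\qquad x^\perp=\pi(-x_0,0)\,\mathsf e[\theta^\perp\cdot F]\,\Gamma .$$
The factor $\pi(x_0/T,0)$ tends to the identity. The factor $e(c_0y)$ is central, and is nearly constant on short intervals. So for fixed $\theta^\perp$, (RS) shows that the image of $dy$ on any bounded interval converges to an integral of central translates of $\mu_{x^\perp}$. This limit is $H_\xi$-invariant. Dominated convergence in $\theta^\perp$ proves the claim.

*The measure $\nu$ is $H_\xi$-invariant.* For fixed $y$,
$$x_T(\theta+y\xi/T^2)=\mathsf e\big[yT^{-2}\xi\cdot F(T\,\cdot)\big]\,x_T(\theta),$$
and the operator on the right tends to $u(y)$ in $\mathcal J$. Changing variables in $\theta$ gives $u(y)_*\nu=e(y\,\xi\cdot b_\infty)\nu$. So $\varrho$ transforms by a character of $\{u(y)\}$ in the unitary representation of $H_\xi$ on $L^2(\mu)$. The same holds for its component orthogonal to the invariant vectors. By the Howe–Moore theorem, the matrix coefficients of that component tend to zero, so the component vanishes. Thus $\varrho$ is invariant, and so is $\nu$.

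*The distribution $\Xi$ vanishes.* It is fixed by every $H_\xi$, so it is killed by $\mathfrak g$. The element $X(A)$ acts as multiplication by $\pi i\,x^{\mathsf T}Ax$. By Lemma 4(1), $\Xi$ is supported at the origin, and so is a finite combination of derivatives of the Dirac mass. The dilation $\mathsf a_T$ multiplies a derivative of order $j$ by $T^{-n/2-j}$. Since $\mathsf a_T$ fixes $\Xi$, we get $\Xi=0$. ∎

## 6. Proof of the main results

**Proposition 11.** *Assume (A) or (B). Let $w\in C_c^\infty(\mathbb R^n)$, $\psi\in C_c(\mathbb R^r)$ and $C>0$. Uniformly for $|b|\le CT^2$,*
$$T^{2r-n}\int\psi(\theta)S_T(\theta)e(-\theta\cdot b)\,d\theta=\mathfrak J_w(b/T^2)\sum_{\theta\in\mathbb R^r}\psi(\theta)c(\theta)e(-\theta\cdot b)+o(1).\tag{12}$$
*The series converges absolutely.*

*Proof.* Let $\mathcal B$ be a closed cube containing the support of $\psi$. For fixed $\theta_0$ and $\xi$,
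$$T^{-n}S_T(\theta_0+\xi/T^2)\to c(\theta_0)I_w(\xi).\tag{13}$$
This follows from periodicity if $\theta_0\cdot F$ is rational, and from Weyl's equidistribution theorem otherwise.

*Convergence.* Suppose $|c(\theta_0)|^2\ge1/K$. Apply (10), (11) and (13) to a fixed weight of integral one. For large $T$ they give $\alpha(\Lambda_{T,\theta})\gg T^n/K$ at $\theta=\theta_0$, and hence whenever $|\theta-\theta_0|\le T^{-2}$. Letting $T\to\infty$ in Theorem 9, we see that $\mathcal B$ contains $O(K^{1/2-\delta})$ such points $\theta_0$. Summing over dyadic $K$ gives $\sum_{\theta\in\mathcal B}|c(\theta)|<\infty$.

*Major arcs.* Fix a large $K$. If $\theta\in\mathcal B$ and $\alpha(\Lambda_{T,\theta})\ge T^n/K$, then $\theta$ lies in
$$E_v(T)=\{\theta\in\mathcal B:T^n\|a_Tu_\theta v\|\le K\}$$
for some nonzero $v\in V_{\mathbb Z}$. By (4), $\|v\|\ll K$, so only finitely many $v$ occur.

The sets $E_v(T)$ are compact and decrease as $T$ grows. So each is either eventually empty, or contains one fixed point for all $T$. By Lemma 6 and the bound $D(\xi)\gg|\xi|$, they have diameter $O(K^2T^{-2})$. Hence there are a finite set $\mathcal R$ and a number $K'$, both independent of $T$, such that for large $T$,
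$$\alpha(\Lambda_{T,\theta})<T^n/K\quad\text{on }\mathcal B\setminus\mathfrak M,\qquad\text{where }\ \mathfrak M=\bigcup_{\theta_0\in\mathcal R}\{|\theta-\theta_0|\le K'T^{-2}\}.$$
Enlarge $\mathcal R$ and $K'$ so that $\sum_{\mathcal B\setminus\mathcal R}|c(\theta)|$ and $\int_{|\xi|>K'}|I_w|$ are less than $1/K$. By (13) and dominated convergence, the contribution of $\mathfrak M$ to the left side of (12) is the stated main term plus $O(1/K)+o(1)$, uniformly in $b$.

*Minor arcs.* Choose $\chi\in C_c(\mathcal X)$ with $0\le\chi\le1$ and $\chi=1$ on $\{\alpha\le K\}$. In (10), write $\Theta_w=\chi\Theta_w+(1-\chi)\Theta_w$. By (11) and Theorem 9, the second piece contributes over $\mathcal B\setminus\mathfrak M$
$$\ll\sum_{\substack{M\text{ dyadic}\\K/2\le M\le T^n/K}}\min(M,T^n/M)^{-\delta}\ll K^{-\delta}.$$
Since $\operatorname{meas}\mathfrak M\to0$, the first piece contributes
$$T^{2r-n/2}\Big(\int\chi\Theta_w\,d\nu_{T,b}+o(1)\Big).$$
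If $n>4r$, this tends to zero.

If $n=4r$, any sequence of pairs $(T,b)$ with $T\to\infty$ and $|b|\le CT^2$ has a subsequence as in Proposition 10. Along that subsequence the contribution tends to
$$\int\chi\Theta_w\,d\nu=-\int(1-\chi)\Theta_w\,d\nu\ll K^{-\delta},$$
with an implied constant independent of the subsequence. Letting $K\to\infty$ proves (12). ∎

**Proof of Theorem 1.** By linearity we may assume $w\ge0$. If $|b|>CT^2$ with $C$ large, both the sum and the main term vanish. So assume $|b|\le CT^2$.

Let $\phi$ be a continuous integrable function on $\mathbb R^s$ whose Fourier transform $\hat\phi$ has compact support. For $\theta=(\theta',\theta'')\in\mathbb R^k\times\mathbb R^s$ put
$$\psi(\theta)=\hat\phi(\theta'')\prod_{i\le k}\max(0,1-|\theta_i|).$$
The $\mathbb Z^k$-translates of the product sum to $1$. Hence
$$\int\psi(\theta)S_T(\theta)e(-\theta\cdot b)\,d\theta=\sum_{f(x)=b'}w(x/T)\,\phi(P(x)-b'').$$
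By (I) and the linear independence of the $F_i$, we have $c(\theta)=0$ unless $\theta''=0$ and $\theta'\in\mathbb Q^k$. So the series in (12) equals $\mathfrak S(b')\int\phi$.

The Beurling–Selberg construction gives such functions $\phi_-\le1_U\le\phi_+$ with $\int(\phi_+-\phi_-)$ arbitrarily small. Since $\mathfrak S$ and $\mathfrak J_w$ are bounded, the theorem follows. ∎

**Proof of Corollary 2.** For fixed $b$, we have $\mathfrak J_w(b/T^2)\to\mathfrak J_w(0)$. The functional $w\mapsto\mathfrak J_w(0)$ is a positive Radon measure, homogeneous of degree $n-2r$. It therefore gives no mass to the boundary of $[-1,1]^n$, and we may approximate the indicator of this cube from above and below by smooth weights. By the implicit function theorem, the support of this measure contains every nonsingular real zero of $Q$.

By absolute convergence and the Chinese remainder theorem, $\mathfrak S(b')$ is the absolutely convergent product of the densities
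$$\lim_{j\to\infty}p^{-j(n-k)}\,\#\{x\bmod p^j:f(x)\equiv b'\bmod p^j\}.$$
By Hensel's lemma, the density at $p$ is positive when there is a nonsingular $\mathbb Z_p$-solution. This proves parts 2 and 3, and the asymptotic formula and Hasse principle in part 1.

For weak approximation, represent the prescribed $p$-adic points by vectors in $\mathbb Z_p^n$. Choose $x_0\in\mathbb Z^n$ congruent to them modulo a product $q$ of high powers of the relevant primes. Apply Theorem 1 to $F(x)=Q(x_0+qx)-Q(x_0)$ and $b=-Q(x_0)$, with $w$ supported near a representative of the prescribed real point. All the local densities are positive, so the required rational points exist. ∎
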